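\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\cHom}{\mathcal{H}om}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Spec}{Spec}

\title{Adjoints, d\'ecalage, and crepant resolutions}
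\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We embed the perfect complexes on any quasi-projective Gorenstein scheme of characteristic zero into a smooth category whose Serre functor preserves them. The left and right adjoints of the pushforward then agree. Thus every Gorenstein singularity, rational or not, has a weakly crepant categorical resolution in the sense of Kuznetsov.
\end{abstract}

A \emph{categorical resolution} of a scheme $X$ is a smooth dg category $\cC$ together with functors
$$\pi^*\colon \Perf X \to \cC, \qquad \pi_*\colon \cC \to D^b(X),$$
where $\pi^*$ is fully faithful and left adjoint to $\pi_*$ \cite{Kuz, KL}. Kuznetsov calls it \emph{weakly crepant} if $\pi^*$ is a right adjoint as well:
\begin{equation}\label{crepant}
\Hom_{\cC}(F, \pi^* P) \cong \Hom_X(\pi_* F, P), \qquad F \in \cC,\ P \in \Perf X.
\end{equation}
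For an ordinary resolution $\tilde X$ of a Gorenstein variety with rational singularities, the right adjoint is $\pi^*(-) \otimes \omega_{\tilde X/X}$. So \eqref{crepant} generalizes the usual notion of crepancy, which often cannot be achieved geometrically.

Kuznetsov and Lunts proved that categorical resolutions always exist in characteristic zero \cite{KL}. Weakly crepant ones have been constructed for particular classes of singularities. These include singularities whose exceptional divisor has a suitable Lefschetz decomposition \cite{Kuz}, varieties with a wonderful resolution \cite{Abuaf1}, quotient singularities \cite{Abuaf2}, nodes \cite{Cattani, KSh}, and singularities with a noncommutative crepant resolution \cite{VdB}. To our knowledge the general existence problem has remained open, even for rational singularities. We solve it here.

To allow noncompact $X$, we work relative to a smooth connected quasi-projective variety $S$ over a field $k$ of characteristic zero. Categories and functors are $S$-linear in the sense of \cite{Perry}, so there are mapping complexes $\cHom_S(F,G) \in D_{qc}(S)$. A category is \emph{proper} if these are perfect. It is \emph{regular} if, in addition, it is smooth over $k$ and all its left and right modules with values in $\Perf S$ are representable. A regular category has a Serre functor $\Phi$, defined by $\cHom_S(F, \Phi G) = \cHom_S(G,F)^\vee$.

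\begin{theorem}\label{main}
A closed subscheme $X \subset S$ is Gorenstein if and only if there is a fully faithful functor $\pi^*\colon \Perf X \to \cC$ to a regular category whose Serre functor preserves $\Perf X$. Any such functor is a weakly crepant categorical resolution.

One can choose $\pi^*$ to be an equivalence over the complement of the singular locus of $X$. If $S$ is projective, one can also choose $\cC$ to be an admissible subcategory of the derived category of a smooth projective scheme.
\end{theorem}

\begin{remark}
The scheme $X$ need not be reduced, normal, or a local complete intersection. We do not claim that $\cC$ is minimal or strongly crepant. Nor do we embed $\cC$ in the derived category of a \emph{birational} model of $X$, as is done in \cite{Abuaf1} for wonderful resolutions. We leave that stricter problem, for rational singularities, open.
\end{remark}

Our starting point is a note of Kuwagaki and Shende \cite{KwS}. They study sequences $0 \to \cK \to \cC \to \cS \to 0$ in which the Serre functor of $\cC$ preserves $\cK$, and they find the morphisms at infinity in the cone between a right and a left adjoint. We use the cone between the two adjoints of $\pi_*$ to construct such sequences. That cone is the obstruction to \eqref{crepant}, and it can be deleted whenever it lies in a regular subcategory orthogonal to $\cK$ (Lemma~\ref{delete}).

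To arrange this, we blow up the ambient space along smooth centers $Z$. The strict transform of $X$ need not be Gorenstein, so we replace it by a derived scheme which always is. It is obtained by dividing all the differentials in a resolution of $\cO_X$ by the equation of the exceptional divisor. Let $c$ and $r$ be the codimensions of $X$ and $Z$, and put
$$a = r - 1 - c.$$
From a crepant resolution of the transform we obtain one of $X$: we delete $a$ copies of $D^b(Z)$ if $a \ge 0$, and we adjoin $-a$ copies if $a<0$. Hironaka's theorem makes the transform empty after finitely many steps.

Several ingredients come from elsewhere. The division is Deligne's d\'ecalage \cite{Deligne}, in the form given by Berthelot and Ogus \cite{BO}; its use together with blowups to simplify perfect complexes appears in \cite{Stacks}. The dichotomy on the sign of $a$ is modeled on Orlov's theorem for graded Gorenstein rings \cite{OrlovGr} and on windows in geometric invariant theory \cite{BFK, HL}. Deleting blocks is Kuznetsov's method \cite{Kuz}, and adjoining them by means of filtered modules follows \cite{KL, Efimov}.

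Before the proof, here are three examples.

\begin{example}[Hypersurfaces]
Let $X$ be a hypersurface with multiplicity $d$ along $Z$. Its transform is the divisor $\tilde X + (d-1)E$, where $\tilde X$ is the strict transform and $E$ is the exceptional divisor. For instance, take $X = \Spec k[x]/x^d \subset \mathbb{A}^1$ and $Z = \{0\}$. Then $a=-1$, and each step lowers $d$ by one and adjoins one exceptional object. So $\cC$ has a full exceptional collection of length $d$, as does the derived category of the Auslander algebra.
\end{example}

\begin{example}[Smooth varieties]
If $X$ is smooth and $Z \subsetneq X$, the transform is the blowup of $X$ along $Z$, and $a$ is its discrepancy. The deleted categories are the $a$ copies of $D^b(Z)$ in the blowup formula. If $Z = X$, the transform is empty and $a = -1$, and we adjoin $D^b(X)$ to the zero category.
\end{example}

\begin{example}[Singularity categories]
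Let $X$ be projective and Gorenstein. Then Theorem~\ref{main} supplies a sequence satisfying the hypotheses of \cite{KwS}, with $\cK = \Perf X$ and $\cS = \cC/\cK$. Write $i$ for the pullback from $\cS$-modules to $\cC$-modules, and $i^L$ for its left adjoint. The pseudo-perfect $\cK$-modules form $D^b(X)$, so the main theorem of \cite{KwS} gives
$$\Hom_{D^b(X)/\Perf X}(\pi_*F, \pi_*G) = \Cone\big(\Hom(ii^L F, G) \to \Hom(F, ii^L G)\big).$$
\end{example}

\vspace{2mm}
We now prove Theorem~\ref{main}.
\vspace{2mm}

All functors are derived. Small categories are pretriangulated and idempotent complete, and ``generate'' allows direct summands. In a semiorthogonal decomposition $\langle \cC_1, \cC_2\rangle$ there are no morphisms from $\cC_2$ to $\cC_1$. We freely use the standard properties of regular categories collected in Appendix~\ref{regular}.

For brevity, a \emph{crepant resolution} of a proper category $\cK$ will mean a fully faithful embedding into a regular category whose Serre functor sends $\cK$ into $\cK$. There are two formal ways to modify one.

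\begin{lemma}\label{adjoin}
Let $\cW = \langle \cK', \cB \rangle$ be proper, with $\cB$ regular, and assume that the inclusion $\cK' \subset \cW$ has a right adjoint. If $\cK'$ has a crepant resolution, then so does $\cW$.
\end{lemma}

\begin{proof}
Let $\gamma\colon \cB \to \cK'$ be the restriction of the right adjoint, so that $\cW$ is the gluing of $\cK'$ and $\cB$ along $\gamma$. Given a crepant resolution $\cK' \subset \cC'$, let $\cC^+ = \langle \cC', \cB\rangle$ be the gluing along $\cB \to \cK' \subset \cC'$. It is regular and contains $\cW$.

Let $\alpha$ and $\beta$ be the left and right adjoints of $\cC' \subset \cC^+$. An object $y \in \cC^+$ sits in a triangle $B \to y \to \alpha y$ with $B \in \cB$. Applying $\beta$ gives a triangle $\gamma B \to \beta y \to \alpha y$. Therefore
$$y \in \cW \iff \alpha y \in \cK' \iff \beta y \in \cK'.$$
For $F \in \cC'$ we have
$$\cHom_S(F, \beta \Phi_{\cC^+} y) = \cHom_S(y,F)^\vee = \cHom_S(\alpha y, F)^\vee,$$
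so $\beta \Phi_{\cC^+} y \cong \Phi_{\cC'} \alpha y$. If $y \in \cW$, this object lies in $\cK'$, and hence $\Phi_{\cC^+} y \in \cW$.
\end{proof}

\begin{lemma}\label{delete}
Let $\cK$ and $\cQ$ be subcategories of a regular category $\cC^+$, with $\cQ$ regular and $\cHom_S(\cK, \cQ) = 0$. Suppose that, for each $P$ in a generating set of $\cK$, there is a morphism $P' \to \Phi_{\cC^+} P$ with $P' \in \cK$ and with cone in $\cQ$. Then $\cK \subset {}^\perp \cQ$ is a crepant resolution.
\end{lemma}

\begin{proof}
The category $\cC = {}^\perp\cQ$ is a semiorthogonal component of $\cC^+$, so it is regular. For $F \in \cC$,
$$\cHom_S(F, P') = \cHom_S(F, \Phi_{\cC^+} P) = \cHom_S(P,F)^\vee.$$
Thus $\Phi_\cC P \cong P' \in \cK$. The objects which $\Phi_\cC$ sends into $\cK$ form a thick subcategory, so they include all of $\cK$.
\end{proof}

Next we introduce the derived schemes on which we will induct. Let $M$ be a smooth connected variety with a projective birational morphism $q\colon M \to S$. A \emph{Gorenstein algebra of codimension $c$} on $M$ is a sheaf $\cA$ of commutative dg $\cO_M$-algebras such that:
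\begin{itemize}
\item $\cA$ is a bounded, generically acyclic complex of vector bundles in degrees $\le 0$, with $\cA^0 = \cO_M$;
\item locally on $M$, there is a chain map $\tau\colon \cA \to \cO_M[c]$ for which the pairing $\tau(uv)$ induces a quasi-isomorphism $\cA \to \cA^\vee[c]$.
\end{itemize}
Here $\cA^\vee = \cHom(\cA, \cO_M)$, which is therefore a perfect $\cA$-module. The category $\Perf \cA$ is proper. It is generated by the modules $V \otimes \cA$, for $V$ a vector bundle on $M$.

For $x \in M$, put $b(x) = \dim H^*(\cA \otimes k(x))$. Near $x$ we can split the underlying complex as
\begin{equation}\label{split}
\cA = F \oplus F',
\end{equation}
where $F'$ is a sum of shifts of $(\cO \xrightarrow{1} \cO)$, and $F$ is a free complex of total rank $b(x)$ whose differential $d_F$ vanishes at $x$. If $b(x) > 0$, the unit is nonzero in $H^0(\cA \otimes k(x))$, so $F^0 = \cA^0$. The pairings $F^i \otimes F^{-c-i} \to \cO$ given by $\tau$ are perfect at $x$, hence near $x$. In particular $F$ lies in degrees $[-c,0]$.

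Let $N$ be the total rank of $\cA$; it is even, and so is each $b(x)$. Fix an even integer $b$ with $0<b \le N$ and $b(x) \le b$ for all $x$. Let $\fb \subset \cO_M$ be the ideal of minors of size $(N-b)/2+1$ of the differential, viewed as an endomorphism of $\bigoplus_i \cA^i$. By \eqref{split}, this is the unit ideal near points with $b(x) < b$. Near points with $b(x) = b$, it is generated by the entries of $d_F$.

Now let $Z$ be a nonempty smooth connected closed subvariety of the zero locus of $\fb$. Write $I$ for its ideal, $r$ for its codimension, and $p\colon M' \to M$ for the blowup, with exceptional divisor $E$. We allow $r = 1$. Setting $I^j = \cO_M$ for $j \le 0$, form the extended Rees algebra
$$\cT = \bigoplus_{j \in \mathbb{Z}} I^j.$$
We call this grading the \emph{weight} and indicate it by subscripts, with $G(l)_j = G_{l+j}$. Let $t \in \cT_{-1}$ be the element $1 \in I^{-1}$. Then $\cT/t$ is the symmetric algebra over $\cO_Z$ of the conormal bundle. A graded $\cT$-module determines a sheaf on $M'$, and $\cT(1)$ determines $\cO(-E)$.

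The \emph{d\'ecalage} of $\cA$ is $\cR = \bigoplus_{j \in \mathbb{Z}} \cR_j$, where $\cR_j \subset \cA$ is the subcomplex
$$\cR_j^i = \{ u \in I^{j+i} \cA^i \mid du \in I^{j+i+1} \cA^{i+1} \}.$$
By the Leibniz rule, $\cR$ is a graded commutative dg $\cT$-algebra. We have $\cR^0 = \cT$, and $\cR_j = \cA$ for $j \le 0$. Let $\cA'$ be the dg algebra on $M'$ determined by $\cR$, and write $\cR^\vee = \cHom_\cT(\cR, \cT)$.

\begin{lemma}\label{transform}
\begin{enumerate}
\item $\cR$ is a bounded complex of locally free graded $\cT$-modules. Near a point of $Z$, it is homotopy equivalent to a free complex with generators in weights $[0,c]$, the unit being the only generator of weight $0$.
\item Locally on $M$, there is a quasi-isomorphism of $\cR$-modules $\cR^\vee \simeq \cR(c)[-c]$.
\item $\cA'$ is a Gorenstein algebra of codimension $c$ and total rank $N$. It satisfies $b(x') \le b$ for all $x' \in M'$, and its ideal of minors, for the same $b$, is $\fb' = \fb \cdot \cO_{M'}(E)$.
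\end{enumerate}
\end{lemma}

\begin{proof}
Away from $Z$, the element $t$ is invertible and $\cR = \cA \otimes \cT$, so there is nothing to check. Near a point of $Z$ we use \eqref{split}; the d\'ecalage depends only on the underlying complex, and commutes with direct sums.

A summand $(\cO \xrightarrow{1} \cO)$ in degrees $i, i+1$ becomes the contractible complex $\cT(i+1) \xrightarrow{1} \cT(i+1)$. The entries of $d_F$ lie in $\fb \subset I$. Hence $F$ becomes the free complex with terms $F^i \otimes \cT(i)$, whose differential is $d_F$ with its entries regarded as elements of $\cT_1 = I$. The generators in degree $i$ have weight $-i$. This proves (1).

The map $\tau$ induces a chain map $\cR \to \cT(-c)[c]$, and so a map of $\cR$-modules $\cR \to \cR^\vee(-c)[c]$. On the summands coming from $F$, it is given by the perfect pairings $F^i \otimes F^{-c-i} \to \cO$. The other summands are contractible. This proves (2).

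Sheafifying (1) and (2) shows that $\cA'$ is a Gorenstein algebra of codimension $c$. Locally it is the sum of a contractible complex and a complex of rank $b$ with differential $p^*d_F/s$, where $s$ is an equation of $E$. This proves (3).
\end{proof}

We compare $\Perf \cA$ with $\Perf \cA'$ inside a category of filtered modules. Let $\cF$ be the derived category of quasi-coherent graded dg $\cR$-modules $G$ such that $t\colon G_{j+1} \to G_j$ is a quasi-isomorphism for all $j<0$. For $j \ge 0$, the module $P_j = \cR(-j)$ lies in $\cF$, and
$$\cHom_M(P_j, G) = G_j.$$
The twists of the $P_j$ by vector bundles on $M$ are compact generators of $\cF$. Put
$$\gr_j G = \Cone(t\colon G_{j+1} \to G_j).$$
This is the weight $j$ part of $G \otimes_\cT \cT/t$, so we regard it as an object of $D_{qc}(Z)$. By Lemma~\ref{transform}(1),
\begin{equation}\label{gr}
\gr_j \cR = 0 \ \text{ for } j<0, \qquad \gr_0 \cR = \cO_Z, \qquad \gr_j \cR \in D^b(Z) \ \text{ for all } j.
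\end{equation}
Sheafification is a functor $\rho\colon \cF \to D_{qc}(\cA')$, with $\rho P_j = \cA'(jE)$. Its right adjoint $\sigma$ therefore satisfies
$$(\sigma H)_j = p_* H(-jE), \qquad j \ge 0.$$
Sheafification depends only on large weights, so $\rho\sigma \cong \mathrm{id}$, and $\sigma$ is fully faithful. We will also use the standard isomorphisms for a smooth blowup:
\begin{equation}\label{blowup}
I^j \xrightarrow{\ \sim\ } p_*\cO(-jE), \qquad j \ge 1-r.
\end{equation}

With $a = r-1-c$ as before, set
$$m = \max(0,-a), \qquad n = a+m = \max(0,a).$$
Let $\cW \subset \cF$ be the full subcategory of those $G$ such that:
\begin{itemize}
\item $\rho G \in \Perf \cA'$;
\item the unit $G \to \sigma\rho G$ is an isomorphism in weights $\ge m$;
\item $\gr_j G \in D^b(Z)$ for $0 \le j < m$.
\end{itemize}
These conditions are local on $M$, and are preserved by cones, summands, and tensoring with $\Perf M$. Let $\cB \subset \cW$ consist of the objects which vanish in weights $\ge m$.

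\begin{lemma}\label{window}
The category $\cW$ is proper, and $\cW = \langle \sigma \Perf \cA', \cB\rangle$. The category $\cB$ has a semiorthogonal decomposition into $m$ copies of $D^b(Z)$. The inclusion $\sigma\Perf \cA' \subset \cW$ has a right adjoint.
\end{lemma}

\begin{proof}
For $H \in \Perf \cA'$ and $j \ge 0$ we have
\begin{equation}\label{grsigma}
\gr_j \sigma H = p_{E*}\big(H(-jE)|_E\big),
\end{equation}
where $p_E\colon E \to Z$ is the projection. This is coherent, so $\sigma H \in \cW$. For $G \in \cW$, the fiber of $G \to \sigma\rho G$ lies in $\cB$. Since $\rho$ kills $\cB$, there are no morphisms from $\cB$ to $\sigma H$. This gives the first decomposition.

For $0 \le j < m$, let $\nabla_j\colon D_{qc}(Z) \to \cF$ be the right adjoint of $\gr_j$. Then
$$(\nabla_j K)_i = \cHom_Z(\gr_{j-i}\cR, K), \qquad i \ge 0.$$
By \eqref{gr}, $\nabla_j K$ vanishes in weights $>j$, and the counit $\gr_j \nabla_j K \to K$ is an isomorphism. So $\nabla_j$ embeds $D^b(Z)$ fully faithfully in $\cB$, and there are no morphisms from $\nabla_i K$ to $\nabla_j K'$ when $i<j$. If $G \in \cB$ vanishes in weights $>j$, the fiber of $G \to \nabla_j \gr_j G$ vanishes in weights $\ge j$. By induction on $j$,
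$$\cB = \langle \nabla_{m-1} D^b(Z), \dots, \nabla_0 D^b(Z) \rangle.$$
For $G \in \cW$, the complexes $\cHom_S(G, \nabla_j K) = \cHom_S(\gr_j G, K)$ and $\cHom_S(G, \sigma H) = \cHom_S(\rho G, H)$ are perfect. Hence $\cW$ is proper.

For the last assertion, it suffices to represent the functor $H \mapsto \cHom_S(\sigma H, \nabla_j K)$ on $\Perf \cA'$, for $K \in D^b(Z)$. By \eqref{grsigma} and Grothendieck duality, it is represented by
$$\cA'^{\vee} \otimes_{\cO_{M'}} (\iota_* p_E^! K)(jE),$$
where $\iota\colon E \to M'$ is the inclusion. The second factor is perfect because $M'$ is smooth. The first is a perfect $\cA'$-module by Lemma~\ref{transform}(3).
\end{proof}

\begin{lemma}\label{blocks}
The objects $P_0, \dots, P_n$ lie in $\cW$. The functor $K \mapsto K \otimes_\cA P_0$ embeds $\Perf\cA$ fully faithfully in $\cW$. There is a regular subcategory $\cQ \subset \cW$ with $\cHom_S(\Perf \cA, \cQ) = 0$ which contains the cone of
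$$t^n\colon K \otimes_\cA P_0 \to K \otimes_\cA P_n$$
for every $K \in \Perf \cA$.
\end{lemma}

\begin{proof}
By \eqref{blowup}, a free $\cT$-module generated in weight $w$ agrees with the sections of its sheafification in weights $\ge w+1-r$. Near a point of $Z$, the module $P_j$ is a free complex with generators in weights at most $j+c$. For $j \le n$ we have $j+c+1-r \le m$. Together with \eqref{gr}, this shows $P_j \in \cW$. The functor $K \mapsto K \otimes_\cA P_0$ has right adjoint $G \mapsto G_0$, and $(P_0)_0 = \cA$, so it is fully faithful.

For $1 \le j \le n$, put
$$Q_j = \Cone(t\colon P_{j-1} \to P_j) = (\cR/t)(-j) \in \cW.$$
This carries an action of $\cO_Z$. It vanishes in weights $<j$, and its weight $j$ part is $\cO_Z$. Moreover $\cHom_M(Q_j, G)$ is the fiber of $G_j \to G_{j-1}$. Hence
$$\cHom_M(Q_j,Q_j) = \cO_Z, \qquad \cHom_M(Q_i,Q_j) = 0 \ \text{ for } i<j, \qquad \cHom_M(P_0,Q_j) = 0.$$
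Restrictions of vector bundles on $M$ generate $D^b(Z)$. So $L \mapsto L \otimes_{\cO_Z} Q_j$ embeds $D^b(Z)$ fully faithfully in $\cW$, and these $n$ subcategories are semiorthogonal. Let $\cQ$ be the subcategory they generate. It is regular, and right orthogonal to $\Perf \cA$. It contains the required cone when $K = V \otimes \cA$, and therefore for every $K \in \Perf \cA$.
\end{proof}

It remains to find the right adjoint of $G \mapsto G_0$.

\begin{lemma}\label{duality}
There are isomorphisms, $M$-linear and natural in $G \in \cW$,
$$\cHom_M(G, \cA^\vee \otimes_\cA P_n) \cong \cHom_M(G_0, \cO_M).$$
\end{lemma}

\begin{proof}
Put $l = m+r-1$ and $D = \cR^\vee(-l)$. Since $l - c = n$, Lemma~\ref{transform}(2) shows that $D$ is locally isomorphic to $P_n[-c]$. In particular $D \in \cW$. By coinduction, morphisms $G \to D$ are the same as morphisms $G \to \cT(-l)$ of graded $\cT$-modules. As $l \ge 0$, we have $\cT(-l)_0 = \cO_M$. Taking the weight zero component therefore gives a map
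\begin{equation}\label{res}
\cHom_M(G, D) = \cHom_{\cT}(G, \cT(-l))_0 \longrightarrow \cHom_M(G_0, \cO_M).
\end{equation}
We claim that \eqref{res} is an isomorphism. This is a local statement about the underlying $\cT$-module of $G$. It is clear away from $Z$, where $t$ is invertible. It holds for the modules $\cT(-j)$ with $0 \le j \le l$, since both sides are then $I^{j-l} = \cO_M$. So it suffices to show that, near each $x \in Z$, the underlying $\cT$-module of $G$ is generated by these modules. By Lemma~\ref{window} there are two cases.

Suppose $G = \sigma H$. Over a small affine neighborhood of $x$, the blowup is closed in a trivial $\mathbb{P}^{r-1}$-bundle. Its perfect complexes are thus generated by the $\cO(jE)$ with $0 \le j < r$. By \eqref{blowup}, the construction $\sigma$ sends these to the modules $\cT(-j)$, and $r-1 \le l$.

Suppose $G \in \cB$. Then $G$ has bounded coherent cohomology over $\cT$. The stalk $\cT_x$ is a regular ring with a unique maximal homogeneous ideal, so $G_x$ has a finite minimal graded free resolution. The weights of its generators occur among the weights of
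$$G \otimes_\cT \cO_Z = (G \otimes_\cT \cT/t) \otimes_{\cT/t} \cO_Z.$$
Here $G \otimes_\cT \cT/t$ lies in weights $[0,m-1]$, and the Koszul resolution of $\cO_Z$ over $\cT/t$ has generators in weights $[0,r]$. So the generators lie in weights $[0,l]$. This proves the claim.

Finally, the maps $D_n \otimes_\cA P_n \to D$ and $t^n\colon D_n \to D_0$ are isomorphisms, because $D$ is locally a shift of $P_n$. Taking $G = P_0$ in \eqref{res} gives $D_0 \cong \cA^\vee$. Hence $D \cong \cA^\vee \otimes_\cA P_n$.
\end{proof}

Thus the left and right adjoints of $G \mapsto G_0$ are given by $P_0$ and $P_n$, and the cone between them lies in $\cQ$.

\begin{proposition}\label{step}
If $\Perf \cA'$ has a crepant resolution, then so does $\Perf \cA$.
\end{proposition}

\begin{proof}
By Lemmas~\ref{window} and~\ref{adjoin}, there is a crepant resolution $\cW \subset \cC^+$. Let $V$ be a vector bundle on $M$, and put
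$$K = V \otimes \omega_{M/S} \otimes \cA^\vee \in \Perf \cA.$$
For $G \in \cW$, Grothendieck duality for $q$ and Lemma~\ref{duality} give
$$\cHom_S(V \otimes P_0, G)^\vee = \big(q_*(V^\vee \otimes G_0)\big)^\vee = q_*\big(V \otimes \omega_{M/S} \otimes G_0^\vee\big) = \cHom_S(G, K \otimes_\cA P_n).$$
Both $\Phi_{\cC^+}(V \otimes P_0)$ and $K \otimes_\cA P_n$ lie in $\cW$, so they are isomorphic by Yoneda's lemma. By Lemma~\ref{blocks}, the map $K \otimes_\cA P_0 \to K \otimes_\cA P_n$ has its cone in $\cQ$. The objects $V \otimes P_0$ generate $\Perf \cA$. Lemma~\ref{delete} now shows that $\Perf\cA \subset {}^\perp\cQ$ is a crepant resolution.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Write $e\colon X \to S$ for the inclusion and $\omega = e^!\cO_S$ for the dualizing complex.

Suppose first that $X$ is Gorenstein. We may assume that $X \ne S$. Treating components separately, we may also assume that $X$ is connected, hence of pure codimension $c$. Choose a Tate resolution of $\cO_X$: a commutative dg algebra with $\cO_S$ in degree $0$ and a vector bundle in each negative degree. For $s > \dim S$, divide it by the dg ideal consisting of the terms of degree $<-s$ and their differentials. Since $S$ is smooth, the quotient $\cA$ is a bounded complex of vector bundles resolving $\cO_X$. The module $\cA^\vee \simeq \omega$ is a line bundle on $X$ placed in degree $c$, and a local generator of it gives $\tau$. So $\cA$ is a Gorenstein algebra of codimension $c$ on $S$, with $\Perf \cA = \Perf X$.

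We now show that $\Perf \cA$ has a crepant resolution for every Gorenstein algebra $\cA$ on every $M$, by induction on $b = \max_x b(x)$. If $b=0$, then $\Perf \cA = 0$. Otherwise, form the ideal $\fb$, which is nonzero since $\cA$ is generically acyclic. Apply Hironaka's order reduction to the marked ideal $(\fb,1)$, in the form of \cite[Theorem 3.69]{Kollar}. It provides a finite sequence of blowups with the following properties:
\begin{itemize}
\item each center is smooth and lies in the zero locus of the current ideal;
\item at each step the current ideal $\fb$ is replaced by $\fb \cdot \cO(E)$;
\item the final ideal is the unit ideal.
\end{itemize}
We may blow up the connected components of each center one at a time. Replace $\cA$ by $\cA'$ at each step. By Lemma~\ref{transform}(3), the current ideal is always the ideal of minors of the current algebra. So the final algebra has $b(x) < b$ everywhere, and has a crepant resolution by induction. Applying Proposition~\ref{step} along the sequence in reverse order gives a crepant resolution of $\Perf \cA$.

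The resulting category $\cC$ is built from categories $D^b(Z)$ by gluing along functors and passing to admissible subcategories. If $S$ is projective, every $Z$ is smooth and projective. Gluing along perfect bimodules preserves the class of admissible subcategories of derived categories of smooth projective schemes \cite[Theorem 4.15]{OrlovGl}, so $\cC$ belongs to this class. The assertion about the smooth locus is checked in Appendix~\ref{smooth}.

Conversely, let $\pi^*\colon \Perf X \to \cC$ be any crepant resolution. For $P \in \Perf X$, write $\Phi\pi^*P = \pi^*P'$. On $\Perf X$, the object $P'$ represents the functor $\cHom_S(P,-)^\vee$, so $P' \cong P \otimes \omega$ by Grothendieck duality. Taking $P = \cO_X$ shows that $\omega$ is perfect, which means that $X$ is Gorenstein.

For $F \in \cC$, the module $\cHom_S(\pi^*(-),F)$ defines an object $\pi_*F \in D_{qc}(X)$. By properness $e_*\pi_*F$ is perfect, so $\pi_*F \in D^b(X)$. Thus $\pi^*$ is a categorical resolution. Since $\pi^*P = \Phi\pi^*(P \otimes \omega^{-1})$, we have
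$$\cHom_S(F, \pi^*P) = \big(e_*(P^\vee \otimes \omega \otimes \pi_*F)\big)^\vee = e_*\cHom_X(\pi_*F, P).$$
Taking global sections gives \eqref{crepant}.
\end{proof}

\appendix

\section{Regular categories over a base}\label{regular}

The facts below are due to Bondal and Kapranov \cite{BK} over a field, with smoothness treated by Lunts and Schn\"urer \cite{LS}. We recall why they hold over $S$.

\emph{If $Z$ is smooth over $k$ and projective over $S$, then $D^b(Z)$ is regular.} Smoothness and properness are standard. A module with values in $\Perf S$ is an object $K \in D_{qc}(Z)$ whose twists by perfect complexes all have perfect pushforward to $S$. Locally on $S$, embed $Z$ in a projective space over $S$. Beilinson's resolution shows that the pushforward of $K$ to this projective space is perfect, so $K \in D^b(Z)$. Left and right modules are exchanged by duality of perfect complexes.

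\emph{A regular subcategory of a proper category is admissible.} The two adjoints send an object $y$ to the objects representing $\cHom_S(-,y)$ and $\cHom_S(y,-)$ on the subcategory.

\emph{A proper category $\cC = \langle \cC_1, \cC_2\rangle$ is regular if and only if $\cC_1$ and $\cC_2$ are.} By \cite[Theorem 3.24]{LS}, $\cC$ is smooth if and only if both components are smooth and the gluing bimodule is perfect. If the components are regular, this bimodule is given by a functor $\cC_2 \to \cC_1$. It is then perfect, because $\cC_2$ is smooth.

For representability, let $\alpha\colon \cC \to \cC_1$ be the projection. Suppose the components are regular, and let $h\colon \cC^{op} \to \Perf S$ be a module. Represent $h|_{\cC_2}$ by an object $y$. The cone of $\cHom_S(-,y) \to h$ vanishes on $\cC_2$, so it is pulled back along $\alpha$ and is represented by an object of $\cC_1$. Hence $h$ is representable. Covariant modules are treated in the same way in the opposite category.

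Conversely, suppose $\cC$ is regular, and let $h$ be a module on $\cC_1$. Represent $h \circ \alpha$ by an object $y$. If $h$ is contravariant, then $y \in \cC_2^\perp = \cC_1$ and $y$ represents $h$. If $h$ is covariant, then $\alpha y$ represents $h$. The case of $\cC_2$ is dual.

\section{The smooth locus}\label{smooth}

Let $U \subset S$ be the complement of the singular locus of $X$, and write a subscript $U$ for base change. Over $U$, the initial function $b(x)$ takes only the values $0$ and $2^c$. So the ideal $\fb$ is trivial over $U$, except in the round of the induction with $b = 2^c$, which begins with $\fb$ equal over $U$ to the ideal of $X$.

The order reduction of \cite[Theorem 3.69]{Kollar} commutes with smooth morphisms, up to empty blowups. Locally on $U$, the ideal of $X$ is the pullback of the ideal of $0 \in \mathbb{A}^c$ along a smooth morphism. For that ideal the only possible center is the origin, and one blowup finishes the process. Hence, over $U$, each center $Z$ is either empty or a connected component of $X \cap U$.

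In Proposition~\ref{step}, suppose that the given resolution of $\Perf \cA'$ is an equivalence over $U$. Then $\cC^+_U = \cW_U$. We show that the new resolution is also an equivalence over $U$.

If $Z$ is empty over $U$, then $\cB_U = \cQ_U = 0$, and $\cW_U = (\Perf \cA')_U = (\Perf \cA)_U$.

Otherwise $r=c$, so $m=1$, $n=0$ and $\cQ = 0$. Near the component $Z_U$, the algebra $\cA$ is locally equivalent to the Koszul complex of $I$. There $\cA'$ is acyclic and $P_0 = \nabla_0 \cO_Z$, while away from $Z_U$ nothing changes. Thus $(\Perf \cA)_U \to \cW_U$ is an equivalence, both sides being $D^b(Z)_U \times (\Perf \cA')_U$.

The construction starts from the zero category, so the claim follows by induction.

\end{document}
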